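# Homogeneous compact spaces without convergent sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that every nonempty compact Hausdorff space is a continuous image of a zero-dimensional homogeneous compact Hausdorff space with no nontrivial convergent sequences. This answers W. Rudin's problem on convergent sequences in homogeneous compacta. It also answers van Douwen's problem, since it gives homogeneous compacta of arbitrarily large cellularity. Along the way we show that every zero-dimensional compactum is a direct factor of a homogeneous one.

## 1. Introduction

A *compactum* is a nonempty compact Hausdorff space, and a *Boolean space* is a zero-dimensional compactum. A space is *homogeneous* if its homeomorphism group acts transitively. A convergent sequence is *nontrivial* if it is not eventually constant.

We consider three long-standing problems; see [1, 7, 10, 11, 12].

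1. **Rudin's problem.** Does every infinite homogeneous compactum contain a nontrivial convergent sequence?
2. **Van Douwen's problem.** Is there a homogeneous compactum with more than $\mathfrak c$ pairwise disjoint nonempty open sets?
3. Is every compactum a continuous image of a homogeneous compactum?

To our knowledge, none of these had been answered in any model of ZFC.

### Previous results

Infinite compact groups are dyadic by the Ivanovskii–Kuz'minov theorem, so they contain nontrivial convergent sequences. The standard compacta without such sequences are not homogeneous: Kunen [7] proved that no product of infinite compact F-spaces is homogeneous, even if further factors of character less than $\mathfrak c$ are allowed. Groznova and Sipacheva [4] extended the theorem on products to wider classes of spaces. With compactness weakened to countable compactness, Hrušák, van Mill, Ramos-García and Shelah [6] constructed in ZFC an infinite group without nontrivial convergent sequences.

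For the second problem, the largest known cellularity was $\mathfrak c$, attained by Maurice [8].

For the third, Motorov proved that $K^\omega$ is homogeneous when $K$ is a first countable Boolean space, and Dow and Pearl [2] removed the compactness assumption. Milovich [12] obtained a positive answer for the weaker property of pin homogeneity. He records that the problem itself was open even for $\omega_1+1$, $\beta\omega$ and $\beta\omega\setminus\omega$.

### New results

We settle all three problems in ZFC.

**Theorem A.** *Every compactum is a continuous image of a homogeneous Boolean space with no nontrivial convergent sequences.*

Applied to the one-point compactification of a discrete space of infinite size $\kappa$, this gives the following.

**Corollary.** *For every infinite cardinal $\kappa$ there is a homogeneous compactum with $\kappa$ pairwise disjoint nonempty open sets and no nontrivial convergent sequences.*

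The proof rests on two further theorems. Let $S=\omega\cup\{\infty\}$ be the convergent sequence.

**Theorem B.** *For every Boolean space $K$ there is a Boolean space $L$ such that $K\times L$ is homogeneous.*

**Theorem C.** *There are a Boolean space $E$ and a continuous surjection $\pi\colon E\to S$ such that:*

1. *the homeomorphisms $h$ of $E$ with $\pi h=\pi$ act transitively on every fibre of $\pi$;*
2. *no sequence $(e_n)_{n<\omega}$ with $\pi(e_n)=n$ converges in $E$.*

The spaces we construct are large, and we make no attempt to minimize their weight.

### Method

We use the scheme by which van Mill [9], following Fedorchuk [3], built a locally connected continuum without nontrivial convergent sequences under CH. One forms an inverse system of length $\omega_1$. At each successor step one passes to a preimage in which a given convergent sequence has no convergent lift. The bonding maps are taken from a class that carries the desired property to the limit. Any nontrivial convergent sequence in the limit would be visible at a countable stage, and so has been killed.

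Van Mill uses cell-like maps to preserve local connectedness. We use pullbacks of the map in Theorem C to preserve homogeneity. We kill all sequences of a given stage at once. This lets every homeomorphism lift, and it removes the need for CH.

The killing map has to be new. In [9] the preimages of the even and the odd terms are given disjoint closures, which is incompatible with transitivity on the limit fibre. Sections 2–5 prove Theorems B and C, and Section 6 builds the inverse system.

## 2. An absorption lemma

In this section the base $B$ is either $S$ or the one-point space $\{\infty\}$.

A *bundle* over $B$ is a Boolean space $W$ together with a continuous surjection onto $B$. Its fibre over $n\in B$ is denoted $W_n$. No local triviality is assumed. An *isomorphism* of bundles is a homeomorphism that commutes with the maps to $B$. The *product* $\bigotimes_i W^i$ is the fibre product over $B$, so its fibre over $n$ is $\prod_i W^i_n$. Bundles over $\{\infty\}$ are just Boolean spaces, with the usual product.

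A *pointed bundle* is a pair $(W,w)$ with $w\in W_\infty$. Isomorphisms and products of pointed bundles respect base points. We call $(W,w)$ a *factor* of $(X,x)$ if $(X,x)\cong(W,w)\otimes(R,r)$ for some pointed bundle $(R,r)$.

The following is a version of the Eilenberg–Mazur swindle, or of Pełczyński's decomposition method.

**Lemma 2.1.** *Let $\mathcal K$ be a class of bundles over $B$ that is closed under products. Suppose that for all $W\in\mathcal K$ and $w\in W_\infty$ there is $X=X(W,w)\in\mathcal K$ such that $(W,w)$ is a factor of $(X,x)$ for every $x\in X_\infty$. Then for every $W\in\mathcal K$ there is $W'\in\mathcal K$ such that the automorphisms of $W\otimes W'$ act transitively on its fibre over $\infty$.*

*Proof.* Put $W^0=W$ and
$$W^{k+1}=\bigotimes_{w\in W^k_\infty}\ \bigotimes_{i<\omega}X(W^k,w).$$
Let $x\in W^{k+1}_\infty$ and $w\in W^k_\infty$. Each of the $\omega$ copies of $X(W^k,w)$, pointed by the corresponding coordinate of $x$, has $(W^k,w)$ as a factor. So the countably infinite power of $(W^k,w)$ is a factor of $(W^{k+1},x)$. Hence
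$$(W^{k+1},x)\cong(W^{k+1},x)\otimes(W^k,w).$$

Let $W'=\bigotimes_{k\ge1}W^k$ and $E=W\otimes W'$. For $x=(x_k)$ and $y=(y_k)$ in $E_\infty$ we obtain
$$(E,x)\cong(W^0,x_0)\otimes\bigotimes_{k<\omega}\big[(W^{k+1},x_{k+1})\otimes(W^k,y_k)\big]\cong(E,x)\otimes(E,y).$$
By symmetry, the right side is also isomorphic to $(E,y)$. ∎

## 3. Matrices with a zero row

Fix a nonempty set $J$, and let $G=2^J$ be the compact group with coordinatewise addition modulo 2. We identify elements of $G$ with subsets of $J$. For a set $V$, we regard $x\in G^V$ as a matrix. It has a *row* $x(v)\in G$ for each $v\in V$, and a *column* in $2^V$ for each $j\in J$.

**Proposition 3.1.** *There are sets $I\subseteq V$, closed sets $C_j\subseteq2^V$ $(j\in J)$ containing $0$, and for each $\gamma\in I$ a continuous action $(g,x)\mapsto T_\gamma^gx$ of $G$ on $G^V$, with the following properties.*

* **(a)** *$T^g_\gamma$ adds $g$ to row $\gamma$ and permutes the other rows.*
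* **(b)** *For every $x\in G^V$ and $j\in J$, if column $j$ of $x$ lies in $C_j$, then so does column $j$ of $T^g_\gamma x$.*
* **(c)** *Let $C$ be the set of $x\in G^V$ whose column $j$ lies in $C_j$ for every $j$. Then every $x\in C$ has $x(\alpha)=0$ for some $\alpha\in I$.*

We begin with a diagonal argument. In the language of [5], it gives an edge-coloured graph with no adapted vertex colouring.

**Lemma 3.2.** *There are a set $I$ and a map $c\colon[I]^2\to J$ such that for every $d\colon I\to J$ there are distinct $\alpha,\beta\in I$ with $d(\alpha)=d(\beta)=c(\alpha,\beta)$.*

*Proof.* Take an infinite cardinal $\lambda>|J|$, and let $I$ be the set of sequences in $J$ of length less than $\lambda$. If $\alpha$ is a proper initial segment of $\beta$, put $c(\alpha,\beta)=\beta(\operatorname{length}\alpha)$. Colour the other pairs arbitrarily.

Given $d$, define $b\colon\lambda\to J$ recursively by $b(\xi)=d(b|\xi)$. Choose $\xi<\eta$ with $b(\xi)=b(\eta)$, and take $\alpha=b|\xi$ and $\beta=b|\eta$. ∎

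*Proof of Proposition 3.1.* Fix $I$ and $c$ as in Lemma 3.2.

**The set $V$.** Its elements are certain finite words
$$v=\alpha_0(\alpha_1,a_1)\cdots(\alpha_n,a_n),\qquad n\ge0,\quad\alpha_i\in I,\quad a_i\subseteq J.$$
We call $\alpha_0$ the *root* of $v$ and $\alpha_n$ its *last index*. Put
$$s(v)=\{\alpha_0,\dots,\alpha_n\},\qquad \Delta(v,\gamma)=\{c(\delta,\gamma):\delta\in s(v)\setminus\{\gamma\}\}\quad(\gamma\in I).$$
Each $\Delta(v,\gamma)$ is a finite subset of $J$.

Let $V$ be the least set of words that contains $I$ and is closed under the following rule: if $v\in V$, if $\gamma\in I$ is not the last index of $v$, and if $\emptyset\ne a\subseteq\Delta(v,\gamma)$, then $v(\gamma,a)\in V$. We use the convention $v(\gamma,\emptyset)=v$.

**The actions on $V$.** Fix $\gamma\in I$. Every element of $V\setminus\{\gamma\}$ is uniquely of the form $v(\gamma,a)$, where the last index of $v\in V$ is not $\gamma$, and $a\subseteq\Delta(v,\gamma)$ may be empty. Let $G_\gamma=\{g_\gamma:g\in G\}$ be a copy of $G$. It acts on $V$ by
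$$\gamma\cdot g_\gamma=\gamma,\qquad v(\gamma,a)\cdot g_\gamma=v\big(\gamma,\ a+(g\cap\Delta(v,\gamma))\big).$$
Appending $(\gamma,a)$ does not change $\Delta(\,\cdot\,,\gamma)$. So for every $v\in V$ we have:

1. $v\cdot g_\gamma$ has the same root as $v$, and $s(v\cdot g_\gamma)\subseteq s(v)\cup\{\gamma\}$;
2. if $g\cap\Delta(v,\gamma)=\emptyset$, then $v\cdot g_\gamma=v$.

By (2), the map $g\mapsto v\cdot g_\gamma$ is locally constant.

Let $\Gamma$ be the free product of the abstract groups $G_\gamma$. It acts on $V$ on the right. Put $F(v,g_\gamma)=g$ if $v=\gamma$, and $F(v,g_\gamma)=0$ otherwise. The formula
$$(v,z)\cdot g_\gamma=(v\cdot g_\gamma,\ z+F(v,g_\gamma))$$
defines an action of each $G_\gamma$, and hence of $\Gamma$, on $V\times G$. Thus $F$ extends to a map $V\times\Gamma\to G$ satisfying
$$F(v,hh')=F(v,h)+F(v\cdot h,h').\tag{3}$$

In the next two claims, $\alpha,\beta\in I$ are distinct and $j=c(\alpha,\beta)$.

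**Claim 1.** *If $h\in\Gamma$ and $\beta\cdot h=\beta$, then $j\notin F(q,h)$ for every $q\in V$ with root $\alpha$.*

By (1) and (3), the elements $h$ satisfying the conclusion form a subgroup. So it suffices to check generators of the stabilizer of $\beta$.

For $v=\beta(\alpha_1,a_1)\cdots(\alpha_n,a_n)\in V$, put $t_v=(a_1)_{\alpha_1}\cdots(a_n)_{\alpha_n}$. Then $\beta\cdot t_v=v$, and $t_\beta=1$. By Schreier's lemma, the stabilizer of $\beta$ is generated by the elements $t_v\,g_\gamma\,t_{v\cdot g_\gamma}^{-1}$, where $v$ has root $\beta$.

If $v=\gamma=\beta$, this element is $g_\beta$. Otherwise write $v=v'(\gamma,a)$ as above; the element is then $t_{v'}\,(g\setminus\Delta(v',\gamma))_\gamma\,t_{v'}^{-1}$. Since $F(q,g_\beta)=0$ for all $q$ with root $\alpha$, it remains to treat
$$h=t\,k_\gamma\,t^{-1},\qquad\text{where $t=t_v$, $v$ has root $\beta$, and $k\cap\Delta(v,\gamma)=\emptyset$.}$$

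Let $q$ have root $\alpha$. Put
$$q'=q\cdot h,\qquad r=q\cdot t,\qquad r'=q'\cdot t.$$
Then $r\cdot k_\gamma=r'$ and $r'\cdot k_\gamma=r$. Applying (3) to $ht=tk_\gamma$ gives
$$F(q,h)=F(q,t)+F(q',t)+F(r,k_\gamma).\tag{4}$$

The last term does not contain $j$. Indeed, it is nonzero only if $r=\gamma$. In that case $\gamma=\alpha$, because $r$ has root $\alpha$. Since $\beta\in s(v)$, we then have $j\in\Delta(v,\gamma)$, so $j\notin k$.

If $r=r'$, then $q=q'$, and the first two terms on the right of (4) cancel.

Suppose that $r\ne r'$. We show that both terms vanish. Apply the letters $(a_i)_{\alpha_i}$ of $t$ to $q$ one at a time. If $F(q,t)\ne0$, then by (3) some letter $(a_i)_{\alpha_i}$ is applied when the current word is the one-letter word $\alpha_i$. All of $\alpha_i,\dots,\alpha_n$ belong to $s(v)$, so (1) gives $s(r)\subseteq s(v)$. Hence $\Delta(r,\gamma)\subseteq\Delta(v,\gamma)$, and (2) gives $r\cdot k_\gamma=r$. This is a contradiction, so $F(q,t)=0$. The same argument with $q',r'$ gives $F(q',t)=0$. Claim 1 follows.

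**Claim 2.** *There is no $h\in\Gamma$ with $j\in F(\alpha,h)\cap F(\beta,h)$.*

Suppose otherwise, and take such an $h$ that is a product of as few letters $g_\gamma$ as possible. Since $F(v,1)=0$, we can write $h=h'g_\gamma$ with $h'$ shorter. By minimality, and by the symmetry between $\alpha$ and $\beta$, we may assume $j\notin F(\beta,h')$.

Then $F(\beta\cdot h',g_\gamma)\ne0$ by (3), so $\beta\cdot h'=\gamma$. Roots are preserved, so $\gamma=\beta$ and $\beta\cdot h=\beta$. Claim 1 now gives $j\notin F(\alpha,h)$, a contradiction.

**Conclusion.** Define
$$(T_\gamma^gx)(v)=x(v\cdot g_\gamma)+F(v,g_\gamma).$$
This is an action of $G$ satisfying (a). It is jointly continuous because each map $g\mapsto v\cdot g_\gamma$ is locally constant.

For $h\in\Gamma$, let $x^h=F(\,\cdot\,,h)\in G^V$. Then $x^1=0$, and $T_\gamma^gx^h=x^{g_\gamma h}$ by (3). Let $C_j$ be the closure in $2^V$ of the set of $j$-th columns of the matrices $x^h$. Column $j$ of $T^g_\gamma x$ is a continuous function of column $j$ of $x$ alone, so (b) holds.

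By Claim 2, no element of $C_{c(\alpha,\beta)}$ takes the value $1$ at both $\alpha$ and $\beta$. Suppose that $x\in C$ has $x(\alpha)\ne0$ for every $\alpha\in I$, and choose $d(\alpha)\in x(\alpha)$. Lemma 3.2 gives distinct $\alpha,\beta$ with $c(\alpha,\beta)\in x(\alpha)\cap x(\beta)$, a contradiction. This proves (c). ∎

## 4. Proof of Theorem B

We apply Lemma 2.1 with $B=\{\infty\}$ and the class of all Boolean spaces.

Let $W$ be a Boolean space and $w\in W$. Embed $W$ in some $G=2^J$, and translate so that $w=0$. With the notation of Proposition 3.1, put
$$X=C\cap W^V.$$
This set is closed and contains $0$, so it is a Boolean space.

Given $x^*\in X$, use (c) to choose $\alpha\in I$ with $x^*(\alpha)=0$. Let $R=\{x\in X:x(\alpha)=0\}$. By (a) and (b), the map
$$X\to W\times R,\qquad x\mapsto\big(x(\alpha),\,T_\alpha^{x(\alpha)}x\big)$$
is a homeomorphism, with inverse $(g,y)\mapsto T_\alpha^gy$. It sends $x^*$ to $(w,x^*)$. So $(W,w)$ is a factor of $(X,x^*)$ for every $x^*\in X$, and Lemma 2.1 applies. ∎

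## 5. Proof of Theorem C

All bundles in this section are over $S$. We present them as closed subsets $W\subseteq S\times2^J$ with $J\neq\emptyset$, and regard each fibre $W_n$ as a subset of $2^J$.

We find a class of bundles that satisfies the hypothesis of Lemma 2.1 and contains a bundle with property 2 of Theorem C.

### 5.1. Tame bundles

Let $\omega^*$ be the set of free ultrafilters on $\omega$. We use no topology on it. Put $\Omega=\omega\times\omega^*$ and
$$\mathcal I=\big\{O\subseteq\Omega:\ \{n:(n,u)\in O\}\notin u\ \text{ for every }u\in\omega^*\big\}.$$
The family $\mathcal I$ is closed under subsets and finite unions.

**Definition.** A bundle $W\subseteq S\times2^J$ is *tame* if there are

* a partition $\mathcal B$ of $J$ into *blocks*,
* a nonempty closed set $P_b\subseteq2^b$ and a set $O_b\in\mathcal I$ for each $b\in\mathcal B$, and
* a point $e_b(t)\in2^b$ for each $b\in\mathcal B$ and $t\in O_b$,

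such that the following two conditions hold.

**(T1)** $W_\infty=\prod_{b\in\mathcal B}P_b$.

**(T2)** For each $t=(n,u)\in\Omega$, the fibre $W_n$ contains the set
$$W[t]=\{w\in2^J:\ w|b=e_b(t)\text{ whenever }t\in O_b,\ \ w|b\in P_b\text{ whenever }t\notin O_b\}.$$

A product of tame bundles is tame: take the disjoint union of the coordinate sets and of the block data. Translating all fibres by a fixed element of $2^J$ also preserves tameness.

### 5.2. The bundle $Z$

Let $J_0$ be the set of all functions $j\colon O\to2$ with $O\in\mathcal I$. For $t\in\Omega$, put
$$Z[t]=\{z\in2^{J_0}:\ z(j)=j(t)\text{ whenever }t\in\operatorname{dom}j\}.$$
Define
$$Z_n=\overline{\bigcup_{u\in\omega^*}Z[(n,u)]}\quad(n<\omega),\qquad Z_\infty=2^{J_0}.$$
These are the fibres of a closed set $Z\subseteq S\times2^{J_0}$. The bundle $Z$ is tame, with singleton blocks and with $P_{\{j\}}=2$, $O_{\{j\}}=\operatorname{dom}j$ and $e_{\{j\}}(t)=j(t)$.

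**Lemma 5.1.** *No sequence $(z_n)_{n<\omega}$ with $z_n\in Z_n$ converges.*

*Proof.* Let $\mathcal A$ be an uncountable almost disjoint family of infinite subsets of $\omega$. For $A\in\mathcal A$, let $\varepsilon_A(n)$ be the parity of $|A\cap\{0,\dots,n-1\}|$. The set $\{(n,u):n\in A,\ A\notin u\}$ belongs to $\mathcal I$. Let $j_A\in J_0$ be the function on this set given by $j_A(n,u)=\varepsilon_A(n)$.

Call $A$ *exceptional* for $(n,z)$ if $n\in A$ and $z(j_A)\ne\varepsilon_A(n)$. If $z\in Z[(n,u)]$, every exceptional $A$ belongs to $u$, so there is at most one. Having two exceptional sets is an open condition on $z$. Hence for every $z\in Z_n$, at most one $A$ is exceptional for $(n,z)$.

Since $\mathcal A$ is uncountable, some $A\in\mathcal A$ is exceptional for none of the pairs $(n,z_n)$. Then $z_n(j_A)$ alternates between $0$ and $1$ as $n$ runs through $A$. ∎

For $O\subseteq\Omega$, put
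$$Z\langle O\rangle=\bigcup_{(n,u)\in O}\{n\}\times Z[(n,u)]\ \subseteq Z.$$

**Lemma 5.2.** *For every $p\in Z_\infty$ there is a map $\varphi_p\colon\Omega\to\Omega$, preserving first coordinates, such that for every $O\in\mathcal I$,*
$$\varphi_p^{-1}(O)\in\mathcal I\qquad\text{and}\qquad(\infty,p)\notin\overline{Z\langle\varphi_p^{-1}(O)\rangle}.$$

*Proof.* Call $O\in\mathcal I$ *heavy* if $(\infty,p)\in\overline{Z\langle O\rangle}$. We use three facts.

* A union of two members of $\mathcal I$ is heavy if and only if at least one of them is.
* A set in which only finitely many first coordinates occur is not heavy.
* Disjoint sets $O,O'\in\mathcal I$ are not both heavy. Indeed, let $j\in J_0$ be $0$ on $O$ and $1$ on $O'$. If $O$ is heavy then $p(j)=0$, and if $O'$ is heavy then $p(j)=1$.

If no set is heavy, let $\varphi_p$ be the identity. Otherwise fix a heavy $H\in\mathcal I$. By the three facts,
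$$r=\{A\subseteq\omega:\ H\cap(A\times\omega^*)\text{ is heavy}\}$$
is a free ultrafilter. Put $\varphi_p(n,u)=(n,r)$ for $(n,u)\in H$, and let $\varphi_p$ be the identity off $H$.

Let $O\in\mathcal I$. The set $A=\{n:(n,r)\in O\}$ is not in $r$, and
$$\varphi_p^{-1}(O)=(O\setminus H)\cup\big(H\cap(A\times\omega^*)\big).$$
Both pieces lie in $\mathcal I$. The first is not heavy because it is disjoint from $H$. The second is not heavy because $A\notin r$. So their union lies in $\mathcal I$ and is not heavy. ∎

### 5.3. Factors of tame bundles

**Proposition 5.3.** *Let $W$ be a tame bundle and $w\in W_\infty$. There is a tame bundle $X$ such that $(W,w)$ is a factor of $(X,\xi)$ for every $\xi\in X_\infty$.*

The construction of Section 4 cannot simply be applied fibrewise, since $C\cap W_n^V$ may be empty. We use $Z$ to switch the column constraints on and off.

*Proof.* Let $W\subseteq S\times G$, where $G=2^J$, with block data $\mathcal B,P_b,O_b,e_b$. After a translation we may assume $w=0$. Take $I,V,C_j,C$ and $T_\gamma^g$ from Proposition 3.1.

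For $p\in Z_\infty$ and $b\in\mathcal B$, Lemma 5.2 provides a clopen set $N_{p,b}\subseteq Z$ with
$$(\infty,p)\in N_{p,b},\qquad N_{p,b}\cap Z\langle\varphi_p^{-1}(O_b)\rangle=\emptyset.\tag{5}$$

**Definition of $X$.** Consider the Boolean space
$$Q=Z\times(C\times G^V)^{Z_\infty},$$
where $Z_\infty$ serves only as an index set. Write its points as
$$\xi=\big(\zeta,(x^p,y^p)_{p\in Z_\infty}\big),\qquad\zeta=(n,z)\in Z,$$
and map $Q$ to $S$ by $\xi\mapsto n$.

For each $p$, form matrices $(\tilde x^p,\tilde y^p)$ from $(x^p,y^p)$ by the following rule:

> For $j\in b\in\mathcal B$, leave the $j$-th columns of the two matrices in place if $\zeta\in N_{p,b}$, and exchange them otherwise.

The sets $N_{p,b}$ are clopen, so this exchange is a continuous involution of $Z\times G^V\times G^V$.

Let $X$ be the set of $\xi\in Q$ such that, for every $p$,
$$\text{all rows of $\tilde x^p$ lie in $W_n$, and all rows of $\tilde y^p$ lie in $W_\infty$.}\tag{6}$$
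Since $W$ is closed in $S\times G$, the set $X$ is closed in $Q$. It is thus a closed subset of $S\times2^{J'}$, where $J'$ is the disjoint union of $J_0$ and two copies of $V\times J$ for each $p$.

**$X$ is a tame bundle.** By (T1), exchanging whole blocks between two elements of $W_\infty$ gives two elements of $W_\infty$. Hence
$$X_\infty=Z_\infty\times\prod_{p\in Z_\infty}\Big((C\cap W_\infty^V)\times\prod_{b\in\mathcal B}P_b^V\Big).$$
We use three kinds of blocks in $J'$.

* The singleton blocks of $Z$ keep their data.
* For each $p$, all the coordinates of $x^p$ form one block. Its closed set is $C\cap W_\infty^V$, which contains $0$. Its member of $\mathcal I$ is $\emptyset$.
* For each $p$ and $b$, the coordinates $V\times b$ of $y^p$ form one block. Its closed set is $P_b^V$, and its member of $\mathcal I$ is $\varphi_p^{-1}(O_b)$. Its prescribed value at $t\in\varphi_p^{-1}(O_b)$ is the matrix all of whose rows equal $e_b(\varphi_p(t))$.

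Condition (T1) holds by the displayed formula. For (T2), let $t=(n,u)$, and consider a point over $n$ whose coordinates lie in the set $X[t]$ determined by these data. Then $z\in Z[t]$ and each $x^p\in C$, so the point belongs to $Q$. Fix $p$ and $v\in V$, and consider a block $b\in\mathcal B$.

* If $\varphi_p(t)\in O_b$, then $\zeta\notin N_{p,b}$ by (5), so the columns in $b$ are exchanged. Hence $\tilde x^p(v)|b=e_b(\varphi_p(t))$ and $\tilde y^p(v)|b=x^p(v)|b\in P_b$.
* If $\varphi_p(t)\notin O_b$, then $x^p(v)|b$ and $y^p(v)|b$ both lie in $P_b$. Hence so do $\tilde x^p(v)|b$ and $\tilde y^p(v)|b$.

Therefore $\tilde y^p(v)\in W_\infty$ and $\tilde x^p(v)\in W[\varphi_p(t)]$. Since $\varphi_p(t)$ has first coordinate $n$, we have $W[\varphi_p(t)]\subseteq W_n$. This verifies (6), and so proves (T2). In particular, every fibre of $X$ is nonempty.

**The factorization.** Let $\xi^*\in X_\infty$, and let $(\infty,p)$ be its $Z$-coordinate. Fix this $p$. By (5), no columns of the pair with index $p$ are exchanged at $\xi^*$. So at this point $\tilde x^p=x^p\in C$. By Proposition 3.1(c), there is $\alpha\in I$ such that the continuous map
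$$f\colon Q\to G,\qquad f(\xi)=\tilde x^p(\alpha),$$
satisfies $f(\xi^*)=0=w$.

For $g\in G$ and $\xi\in Q$, define $g*\xi$ as follows. Leave $\zeta$ and all pairs with index other than $p$ unchanged. Replace $(\tilde x^p,\tilde y^p)$ by $(T_\alpha^g\tilde x^p,\tilde y^p)$, and undo the exchange to obtain the new pair $(x^p,y^p)$.

The new $x^p$ lies in $C$. Indeed, if column $j$ is exchanged, then column $j$ of $x^p$ is a column of $\tilde y^p$ and does not change. Otherwise it is column $j$ of $\tilde x^p$, and it stays in $C_j$ by Proposition 3.1(b).

So $*$ is a continuous, fibre-preserving action of $G$ on $Q$. By Proposition 3.1(a), we have $f(g*\xi)=f(\xi)+g$, and the other rows of $\tilde x^p$ are permuted.

Let $X^-\subseteq Q$ be defined by all the requirements (6) except the single requirement $f(\xi)\in W_n$. Then $X^-$ is closed and invariant under the action. Put $R=\{\xi\in X^-:f(\xi)=0\}$. For each $n\in S$, the map
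$$X_n\to W_n\times R_n,\qquad\xi\mapsto\big(f(\xi),\ f(\xi)*\xi\big)$$
is a bijection, with inverse $(g,\eta)\mapsto g*\eta$. In particular $R$ has nonempty fibres, so it is a bundle.

Both formulas are continuous on the total spaces. They give an isomorphism $X\cong W\otimes R$ that sends $\xi^*$ to $(w,\xi^*)$. ∎

### 5.4. Completion of the proof

By Proposition 5.3, Lemma 2.1 applies to the class of tame bundles. It gives a bundle $D=Z\otimes W'$ whose automorphisms act transitively on $D_\infty$.

It remains to treat the other fibres. Apply Theorem B to $K=\prod_{n<\omega}(D_n)^\omega$, obtaining a homogeneous Boolean space $H=K\times L$. For each $n<\omega$, the space $D_n\times H$ is homeomorphic to $H$, so it is homogeneous.

Let $E=D\times H$, and let $\pi$ be the composition $E\to D\to S$.

For $n<\omega$, the fibre $D_n\times H$ is homogeneous and clopen. Its homeomorphisms extend by the identity to automorphisms of the bundle $E$. On the fibre $D_\infty\times H$, the products of automorphisms of $D$ with homeomorphisms of $H$ act transitively. This proves property 1.

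The bundle $E$ maps continuously to $Z$ over $S$, so property 2 follows from Lemma 5.1. ∎

## 6. Proof of Theorem A

Fix $\pi\colon E\to S$ as in Theorem C. For a Boolean space $Y$, let $\Phi$ be the set of all continuous maps $Y\to S$, and define
$$Y^+=\big\{(y,(e_f)_{f\in\Phi})\in Y\times E^\Phi:\ \pi(e_f)=f(y)\text{ for all }f\in\Phi\big\}.$$
This is a Boolean space, and the projection $\rho\colon Y^+\to Y$ is onto.

**Lemma 6.1.**

1. *Let $h$ be a homeomorphism of $Y$, and let $a,a'\in Y^+$ satisfy $h(\rho(a))=\rho(a')$. Then there is a homeomorphism $h^+$ of $Y^+$ with $\rho h^+=h\rho$ and $h^+(a)=a'$.*
2. *If $(a_n)$ is a sequence in $Y^+$ and the points $\rho(a_n)$ are pairwise distinct, then $(a_n)$ does not converge.*

*Proof.* (1) The map
$$\hat h\big(y,(e_f)_f\big)=\big(h(y),(e_{f\circ h})_f\big)$$
is a homeomorphism of $Y^+$ with $\rho\hat h=h\rho$. The points $\hat h(a)$ and $a'$ lie over the same point of $Y$. So for each $f$, their $f$-coordinates lie in the same fibre of $\pi$. Choose a fibre-preserving homeomorphism $k_f$ of $E$ that carries the first of these coordinates to the second. Let $h^+$ be $\hat h$ followed by $(y,(e_f)_f)\mapsto(y,(k_f(e_f))_f)$.

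(2) Suppose that $(a_n)$ converges. Then $y_n=\rho(a_n)$ converges to some $y$. After dropping at most one term, we may assume $y_n\ne y$ for all $n$.

Choose clopen sets $Y=U_0\supseteq U_1\supseteq\cdots$ such that $y_k\in U_n$ if and only if $k\ge n$. Let $f$ take the value $n$ on $U_n\setminus U_{n+1}$ and the value $\infty$ on $\bigcap_nU_n$. Then $f\in\Phi$ and $f(y_n)=n$. The $f$-coordinates of the points $a_n$ form a convergent sequence in $E$ whose $n$-th term lies over $n$. This contradicts Theorem C. ∎

Now let $K$ be any compactum. It is a continuous image of a Boolean space, for example of the Čech–Stone compactification of $K$ with the discrete topology. By Theorem B, it is therefore a continuous image of a homogeneous Boolean space $M_0$.

Define an inverse system $(M_\alpha)_{\alpha\le\omega_1}$ by
$$M_{\alpha+1}=M_\alpha^+,\qquad M_\delta=\varprojlim_{\alpha<\delta}M_\alpha\quad\text{for limit }\delta.$$
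All the spaces are Boolean, and all bonding maps are onto. So $M=M_{\omega_1}$ maps onto $K$. For $x\in M$, write $x_\alpha$ for its image in $M_\alpha$.

**$M$ is homogeneous.** Let $x,y\in M$. We recursively choose homeomorphisms $h_\alpha$ of $M_\alpha$ that commute with the bonding maps and satisfy $h_\alpha(x_\alpha)=y_\alpha$. The map $h_0$ exists because $M_0$ is homogeneous. At successor steps we use Lemma 6.1(1). At limit steps we take the inverse limit of the earlier homeomorphisms. Then $h_{\omega_1}(x)=y$.

**$M$ has no nontrivial convergent sequences.** Otherwise it contains a convergent sequence $(x^n)$ of pairwise distinct points. Each pair of these points has distinct images at some countable stage. There are only countably many pairs, so for some $\alpha<\omega_1$ the points $x^n_\alpha$ are pairwise distinct. But $(x^n_{\alpha+1})$ converges in $M_\alpha^+$, contrary to Lemma 6.1(2). ∎

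## References

[1] A. V. Arhangel'skii and J. van Mill, *Topological homogeneity*, in: Recent Progress in General Topology III, Atlantis Press, 2014.

[2] A. Dow and E. Pearl, *Homogeneity in powers of zero-dimensional first-countable spaces*, Proc. Amer. Math. Soc. 125 (1997), 2503–2510.

[3] V. V. Fedorchuk, *A compact space having the cardinality of the continuum with no convergent sequences*, Math. Proc. Cambridge Philos. Soc. 81 (1977).

[4] A. Groznova and O. Sipacheva, *Discrete ultrafilters and homogeneity of product spaces*, arXiv:2205.11978.

[5] P. Hell and X. Zhu, *On the adaptable chromatic number of graphs*, European J. Combin. 29 (2008).

[6] M. Hrušák, J. van Mill, U. A. Ramos-García and S. Shelah, *Countably compact groups without non-trivial convergent sequences*, Trans. Amer. Math. Soc. 374 (2021).

[7] K. Kunen, *Large homogeneous compact spaces*, in: Open Problems in Topology, North-Holland, 1990.

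[8] M. A. Maurice, *Compact Ordered Spaces*, Mathematical Centre Tracts 6, Amsterdam, 1964.

[9] J. van Mill, *A locally connected continuum without convergent sequences*, Proceedings of the Ninth Prague Topological Symposium, Topology Atlas, 2002, 347–352; arXiv:math/0204145.

[10] J. van Mill, *Homogeneous compacta*, in: Open Problems in Topology II, Elsevier, 2007.

[11] D. Milovich, *Forbidden rectangles in compacta*, arXiv:1208.3635.

[12] D. Milovich, *Between homeomorphism type and Tukey type*, arXiv:1902.06152.
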